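\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\artanh}{artanh}

\title{The Sharp Inequality between Conformal Area \\ and Willmore Energy for Tori in the $n$-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Li and Yau introduced the conformal area $A_c$ of a surface in a round sphere as a lower bound for its Willmore energy $W$. For tori, the bound $W \geq 2\pi^2$ is now known in every codimension, while the stronger bound $A_c \geq 2\pi^2$ is known to fail.

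We prove that every immersed torus in $\Sp^n$ satisfies $A_c \cdot W \geq 4\pi^4$. Up to M\"obius transformations, equality holds for a one-parameter family of product tori. For centrally symmetric tori, $A_c$ can be replaced by the area itself, and every product torus is extremal. As consequences, we find the least weight on the bending energy for which the Willmore inequality survives, and we solve the area-constrained Willmore problem for $\pi_1$-surjective tori in lens spaces, for all areas up to that of the Clifford torus.
\end{abstract}

\section{Introduction}

\subsection{Background: The Willmore Energy of Tori}

Let $\Sigma$ be a $2$-torus, and let $u \colon \Sigma \to \Sp^n$ be a smooth immersion into the unit sphere of dimension $n \geq 3$. Write $H$ for its mean curvature vector, normalized as half the trace of the second fundamental form. The \textit{area} and the \textit{Willmore energy} of $u$ are
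$$A(u) = \int_\Sigma dA, \qquad\qquad W(u) = \int_\Sigma \left(1 + |H|^2\right) dA.$$
The second is invariant under M\"obius transformations of $\Sp^n$, and the first is not. The basic examples are the \textit{product tori}, by which we mean the embedded surfaces congruent to
$$\T_r = \Sp^1(r) \times \Sp^1\big(\sqrt{1-r^2}\big) \subset \Sp^3 \subset \Sp^n, \qquad 0 < r < 1.$$
The case $r^2 = \frac12$ is the Clifford torus, for which $A = W = 2\pi^2$.

In 1965, Willmore \cite{willmore} conjectured that $W \geq 2\pi^2$ for all tori when $n = 3$. Langer and Singer \cite{langer-singer} verified this for tori of revolution, and Ros \cite{ros} and Topping \cite{topping} did so for centrally symmetric tori. Marques and Neves \cite{marques-neves} proved the conjecture by min-max theory, and in fact obtained the same bound for all surfaces of positive genus in $\Sp^3$. Very recently, Ni and Wang \cite{ni-wang} proved that $W \geq 2\pi^2$ for tori in $\Sp^n$ for every $n$.

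\subsection{Background: Conformal Area}

In 1982, Li and Yau \cite{li-yau} approached the Willmore conjecture through the \textit{conformal area}
$$A_c(u) = \sup_{\phi} A(\phi \circ u),$$
where $\phi$ ranges over the M\"obius group. Clearly $W \geq A_c$. They showed that $A_c \geq 2\pi^2$ on a certain region of the moduli space of tori, and Montiel and Ros \cite{montiel-ros} enlarged this region.

The inequality $A_c \geq 2\pi^2$ is false in general, however, and it fails arbitrarily close to the Clifford torus. Extending a computation of Montiel and Ros, Bryant \cite{bryant} showed that $A_c(\T_r) = A(\T_r)$ for $\frac13 \leq r^2 \leq \frac23$. This number is less than $2\pi^2$ unless $r^2 = \frac12$.

This leaves open the problem of finding the correct form of the inequality. If the conformal area of a torus falls short of $2\pi^2$, how much Willmore energy must the torus have in return? Relatedly, how much of the bending energy $\int |H|^2$ has to be added to the area before the bound $2\pi^2$ is restored? The theorems of Marques--Neves and Ni--Wang show that all of it suffices, and Bryant's computation shows that some of it is necessary.

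\subsection{Main Results}

Our first result answers these questions with a single inequality. We have not seen it conjectured in print, and to our knowledge it is new even for embedded tori in $\Sp^3$.

\begin{thm} \label{thm:main}
Every immersed torus $u \colon \Sigma \to \Sp^n$ satisfies
$$A_c(u)\, W(u) \geq 4\pi^4.$$
Equality holds if and only if $u$ is an embedding onto a M\"obius image of $\T_r$ with $\frac13 \leq r^2 \leq \frac23$.
\end{thm}

Since $W \geq A_c$, the theorem contains the known inequality $W \geq 2\pi^2$ for tori. The proof does not use that inequality. It exhibits one particular M\"obius image for which $A \cdot W \geq 4\pi^4$, and this gives the optimal weight on the bending energy:

\begin{cor} \label{cor:half}
Every immersed torus in $\Sp^n$ has a M\"obius image for which
$$\int_\Sigma \left(1 + \tfrac12 |H|^2\right) dA \geq 2\pi^2.$$
The constant $\frac12$ cannot be replaced by any smaller one.
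\end{cor}

When the torus has enough symmetry, no M\"obius transformation is needed. Call $u$ \textit{symmetric} if there is a subgroup $\Gamma \subset \mathrm{O}(n+1)$, fixing no non-zero vector, such that for each $g \in \Gamma$ we have $g \circ u = u \circ \psi_g$ for some diffeomorphism $\psi_g$ of $\Sigma$. Central symmetry is the case $\Gamma = \{\pm \mathrm{Id}\}$.

\begin{thm} \label{thm:sym}
Every symmetric immersed torus $u \colon \Sigma \to \Sp^n$ satisfies
$$A(u)\, W(u) \geq 4\pi^4.$$
Equality holds if and only if $u$ is an embedding onto a product torus.
\end{thm}

\begin{cor} \label{cor:lens}
Consider an immersed torus of area $\alpha$ in a spherical space form $M^n$, and suppose that the image of its fundamental group in $\pi_1(M)$ has order $N \geq 2$. Then
$$\int |H|^2\, dA \geq \frac{4\pi^4}{N^2\alpha} - \alpha,$$
with equality exactly for quotients of product tori. If $M$ is $\mathbb{RP}^n$ or a $3$-dimensional lens space and $N = |\pi_1(M)|$, then equality is attained for every $\alpha \in (0, 2\pi^2/N]$.
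\end{cor}

The method is as follows. We foliate the flat torus by its shortest closed geodesics. Because the Willmore density is M\"obius invariant at each point, we may apply a \textit{different} M\"obius transformation to each leaf, at the cost of a correction that can be computed exactly. A good choice of these transformations produces a closed curve $Z$ in the unit ball, depending on a parameter $k$, such that
$$A \geq 2\pi \int \left(1 - |Z|^2\right) dy, \qquad\qquad W \geq 2\pi k \int \frac{1 - k|Z|^2}{1 - |Z|^2}\,|Z'|^2\, dy.$$
We choose $k$ and the initial M\"obius position by a fixed point argument. After a change of parameter, Wirtinger's inequality then bounds the product of the right sides by $4\pi^4$ from below.

The closest earlier work is that of Ni and Wang \cite{ni-wang}. They use the same foliation, and they study the curve $U$ of ordinary centers of mass of the leaves, which is our $Z$ for $k = 1$. Using the Gauss map, they bound $\int |U'|^2/(1 - |U|^2)$ from above in terms of $A$ and $W$, with equality for product tori. They then obtain $W \geq 2\pi^2$ by separate estimates on three ranges of moduli. The moving M\"obius transformation, the centers with $k < 1$, and the change of parameter are the new ingredients here. Our balancing argument descends from Hersch \cite{hersch} and Li--Yau \cite{li-yau}. Our centers are a penalized version of the barycenter of Douady--Earle \cite{douady-earle} and Besson--Courtois--Gallot \cite{bcg}.

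\subsection{Open Questions}

\begin{enumerate}
\item Does $A_c \cdot W \geq 4\pi^4$ hold for all orientable surfaces of positive genus? For $n \geq 4$, even $W \geq 2\pi^2$ appears to be open in higher genus. Our area estimate needs the leaves to be connected.
\item Theorem \ref{thm:main} determines the least Willmore energy of a torus with a given conformal area between $\frac{4\sqrt2}{3}\pi^2$ and $2\pi^2$. Do product tori remain optimal for smaller conformal areas?
\item Does every symmetric torus satisfy $\int \sqrt{1 + |H|^2}\, dA \geq 2\pi^2$? All product tori give equality. By Cauchy--Schwarz, this would imply the inequality in Theorem \ref{thm:sym}.
\end{enumerate}

\subsection{Organization}

Section 2 collects standard facts about hyperbolic space, flat tori, and product tori. In $\S$3.1, we compute the Willmore energy using a moving M\"obius transformation. In $\S$3.2 we construct the center curves, and in $\S$3.3 we prove the two lower bounds displayed above. Section 4 combines them for tori in balanced position, and deduces Theorem \ref{thm:sym} and Corollary \ref{cor:lens}. Section 5 shows that every torus can be balanced, which gives Theorem \ref{thm:main} and Corollary \ref{cor:half}. One computation is postponed to the Appendix.

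\section{Preliminaries}

This section sets up notation and records the known facts that we need.

\subsection{M\"obius Images and Hyperbolic Space}

Equip $\R \oplus \R^{n+1}$ with the inner product $\langle \cdot, \cdot \rangle$ of signature $(-,+,\ldots,+)$. Let $\Hy$ be the upper sheet of the hyperboloid $\langle S, S \rangle = -1$, so that $T_S\Hy = S^\perp$, and let $o_0 = (1,0)$. For $q \in \Sp^n$ and $S \in \Hy$, put $\widehat q = (1,q)$ and
$$B_q(S) = \log\left(-\langle S, \widehat q\, \rangle\right), \qquad\qquad \Pi_S(q) = \frac{\widehat q}{-\langle S, \widehat q\,\rangle} - S.$$
The map $\Pi_S$ is a conformal diffeomorphism from $\Sp^n$ onto the unit sphere of $T_S\Hy$, and it multiplies lengths at $q$ by $e^{-B_q(S)}$. The M\"obius transformations of $\Sp^n$ are exactly the maps $\Pi_S$ followed by a linear isometry $T_S\Hy \to \R^{n+1}$.

The function $B_q$ is the Busemann function of $q$. Differentiating along geodesics gives, for $v \in T_S\Hy$,
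\begin{equation} \label{eq:busemann}
\nabla B_q = -\Pi_S(q), \qquad\qquad \nabla_v \nabla B_q = v - \langle v, \Pi_S(q) \rangle\, \Pi_S(q).
\end{equation}
In particular, $B_q$ is convex.

Given an immersed torus $u$, we write $u_S = \Pi_S \circ u$. Thus $u_{o_0} = u$ and $A_c(u) = \sup_S A(u_S)$. For any $o, S \in \Hy$, the vector $o + u_o$ is a positive multiple of $\widehat u$, so
\begin{equation} \label{eq:change}
S + u_S = \frac{o + u_o}{-\langle S, o + u_o \rangle}.
\end{equation}
Let $H_S$, $K_S$, $dA_S$ denote the mean curvature, Gauss curvature, and area form of $u_S$. By the Gauss equation, $1 + |H_S|^2 - K_S$ is half the squared norm of the trace-free second fundamental form. It is classical (see, e.g., \cite{weiner}) that the $2$-form
\begin{equation} \label{eq:density}
\left(1 + |H_S|^2 - K_S\right) dA_S
\end{equation}
is therefore independent of $S$. By Gauss--Bonnet, its integral is $W(u) = W(u_S)$.

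\subsection{Flat Tori and Circle Averages}

By uniformization, we may assume that $u$ is a conformal immersion of the flat torus
$$\Sigma = \R^2 \big/ \big(\mathbb{Z}(2\pi, 0) + \mathbb{Z}(2\pi a, 2\pi b)\big), \qquad |a| \leq \tfrac12, \quad b > 0, \quad a^2 + b^2 \geq 1,$$
with coordinates $(x,y)$. Put $\ell = 2\pi b$. The level sets of $y \colon \Sigma \to \R/\ell\mathbb{Z}$ are circles of length $2\pi$, and we denote the average over them by
$$\E[h](y) = \frac{1}{2\pi}\int_0^{2\pi} h(x,y)\, dx.$$
Integrals in $y$ alone are taken over $\R/\ell\mathbb{Z}$.

We will use \textit{Wirtinger's inequality}: a vector-valued function $h$ with period $L$ and mean zero satisfies $\int |h'|^2 \geq (2\pi/L)^2 \int |h|^2$. Equality holds only if $h$ is a \textit{first harmonic}, meaning that $h(\tau) = C_1 \cos(2\pi\tau/L) + C_2 \sin(2\pi\tau/L)$.

The next lemma says that, seen from far away, each circle is concentrated near a single point.

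\begin{lem} \label{lem:escape}
For $S \neq o_0$, let $\mathbf{n} \in T_S\Hy$ be the unit vector pointing away from $o_0$. As $\mathrm{dist}(o_0, S) \to \infty$, we have, uniformly in $y$,
$$\E\big[1 + \langle u_S, \mathbf{n} \rangle\big] \to 0 \qquad \text{and} \qquad \E\big[B_u(S)\big] \to \infty.$$
\end{lem}

\begin{proof}
Write $S = (\cosh R,\, e \sinh R)$ with $e \in \Sp^n$, and put $c = \langle e, u \rangle$. By (\ref{eq:busemann}),
$$1 + \langle u_S, \mathbf{n} \rangle = 1 - \partial_R B_u(S) = \frac{2(1+c)}{e^{2R}(1-c) + 1 + c}.$$
This is non-increasing in $R$ and tends to $0$ wherever $u \neq e$. An immersed circle passes through $e$ only finitely many times, so the average decreases to $0$. By Dini's theorem, the convergence is uniform in $(e,y)$. Hence $\partial_R \E[B_u(S)] \to 1$ uniformly, which gives the second claim.
\end{proof}

\subsection{Product Tori}

Put $\sigma = 2r\sqrt{1-r^2} \in (0,1]$. On $\T_r$ we have $1 + |H|^2 = \sigma^{-2}$, and so
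\begin{equation} \label{eq:product}
A(\T_r) = 2\pi^2\sigma, \qquad\qquad W(\T_r) = 2\pi^2/\sigma.
\end{equation}

\begin{lem} \label{lem:bryant}
We have $A_c(\T_r) = A(\T_r)$ if and only if $\frac13 \leq r^2 \leq \frac23$.
\end{lem}

\begin{proof}
Bryant \cite{bryant} proved that, in this range, no M\"obius image of $\T_r$ has larger area. Outside this range, we may assume that $r^2 > \frac23$. Let $v$ be a unit vector in the plane of the circle of radius $r$. Along the geodesic leaving $o_0$ with velocity $v$, the function $A(u_S) = \int e^{-2B_u(S)}\, dA$ has first derivative zero at $o_0$. By (\ref{eq:busemann}), its second derivative there is $\int (6\langle v, u\rangle^2 - 2)\, dA = (3r^2 - 2)A(\T_r) > 0$.
\end{proof}

Lemma \ref{lem:bryant} will be used only to discuss sharpness.

\section{The Geometry of Center Curves}

We first bound the Willmore energy from below using an arbitrary closed curve in $\Hy$. We then single out a family of such curves, and prove the two main estimates, Propositions \ref{prop:W} and \ref{prop:A}.

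\subsection{A Formula for the Willmore Energy}

Let $S \colon \R/\ell\mathbb{Z} \to \Hy$ be a smooth closed curve, and define
$$f(x,y) = u_{S(y)}(x,y), \qquad\qquad m(y) = \E[f](y).$$
Both take values in $T_{S(y)}\Hy$. We write $\nabla_y$ for the covariant derivative along $S$, and $m' = \nabla_y m$.

\begin{prop} \label{prop:moving}
For every such curve $S$,
$$W(u) \geq 2\pi \int \langle m', m' + S' \rangle\, dy + \int_\Sigma |\nabla_y(f - m)|^2\, dx\, dy.$$
\end{prop}

\begin{proof}
For $z \in \R/\ell\mathbb{Z}$, write the metric induced by $u_{S(z)}$ as $e^{2\omega}(dx^2 + dy^2)$. Then
$$\omega(x,y,z) = \log|u_x(x,y)| - B_{u(x,y)}(S(z)).$$
The density of the form (\ref{eq:density}) is
$$\left(1 + |H_{S(z)}|^2\right)e^{2\omega} + \omega_{xx} + \omega_{yy}.$$
Since this does not depend on $z$, we may set $z = y$ before integrating. Let a vertical bar denote this substitution. The functions
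$$\omega_{xx}\big| = \partial_x\big(\omega_x\big|\big), \qquad\qquad (\omega_{yy} - \omega_{zz})\big| = \partial_y\big((\omega_y - \omega_z)\big|\big)$$
integrate to zero over $\Sigma$. Discarding the mean curvature term, we obtain
\begin{equation} \label{eq:frozen}
W(u) \geq \int_\Sigma \left(e^{2\omega} + \omega_{zz}\right)\!\big|\; dx\, dy.
\end{equation}

Let $v = S' - \langle S', f \rangle f$. Equation (\ref{eq:busemann}) gives
$$\omega_{zz}\big| = -|v|^2 + \langle f, \nabla_y S' \rangle, \qquad\qquad \nabla_y f = \big(\partial_y u_{S(z)}\big)\big| - v.$$
Since $u_{S(z)}$ is conformal and $\nabla_y f$ is orthogonal to $f$, the second formula yields
$$e^{2\omega}\big| = |\nabla_y f + v|^2 = |\nabla_y f|^2 + 2\langle \nabla_y f, S' \rangle + |v|^2.$$
Substitute these into (\ref{eq:frozen}), and integrate $\langle f, \nabla_y S' \rangle$ by parts. The terms $|v|^2$ cancel, leaving
$$W(u) \geq \int_\Sigma \left(|\nabla_y f|^2 + \langle \nabla_y f, S' \rangle\right) dx\, dy.$$
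The proposition follows because $\E[\nabla_y f] = m'$.
\end{proof}

\subsection{Construction of the Center Curves}

Fix $o \in \Hy$ and $k \in [\frac12, 1]$. Put $F = u_o$ and $U = \E[F]$. Both take values in the Euclidean space $T_o\Hy$, and $|U| < 1$ because $F$ is not constant on any circle.

For $Z$ in the open unit ball of $T_o\Hy$, define
\begin{equation} \label{eq:SZ}
\mathsf{S}(Z) = \frac{(1 - k|Z|^2)\, o + (1-k) Z}{\sqrt{(1 - |Z|^2)(1 - k^2|Z|^2)}}, \qquad\qquad \mathsf{m}(Z) = \frac{o + Z}{-\langle \mathsf{S}(Z), o + Z \rangle} - \mathsf{S}(Z).
\end{equation}
Thus $\mathsf{S}(Z) \in \Hy$, and $\mathsf{m}(Z)$ is a tangent vector at that point. In polar form, if $Z = t\xi$ with $t \geq 0$ and $|\xi| = 1$, then the addition formula for $\tanh$ gives
\begin{equation} \label{eq:polar}
\mathsf{S}(Z) = \cosh s\; o + \sinh s\; \xi, \qquad \mathsf{m}(Z) = kt\, \mathbf{r}, \qquad s = \artanh t - \artanh kt,
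\end{equation}
where $\mathbf{r} = \sinh s\; o + \cosh s\; \xi$ is the radial unit vector.

\begin{prop} \label{prop:center}
For each $y$, there is a unique $Z = Z(y)$ in the open unit ball of $T_o\Hy$ such that
\begin{equation} \label{eq:center}
\E\big[u_{\mathsf{S}(Z)}\big](y) = \mathsf{m}(Z).
\end{equation}
If $k = 1$, then $Z = U$. For $k < 1$, the solution depends smoothly on $(o,k,y)$.
\end{prop}

\begin{proof}
If $k = 1$, then $\mathsf{S}(Z) = o$ and $\mathsf{m}(Z) = Z$, so the claim is immediate.

Suppose $k < 1$. Then $t \mapsto s$ is an odd diffeomorphism from $(-1,1)$ to $\R$, so $\mathsf{S}$ is a diffeomorphism from the open ball to $\Hy$. We may therefore regard $\mathsf{m}$ as a smooth vector field on $\Hy$. By (\ref{eq:polar}), it is the gradient of the non-negative function $\Phi = \int_0^s kt\, ds$ of the distance $s$ from $o$. The Hessian of $\Phi$ has eigenvalues $k\, dt/ds$ and $kt \coth s$, which are positive and tend to $k/(1-k)$ at $o$.

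By (\ref{eq:busemann}), equation (\ref{eq:center}) says that $\mathsf{S}(Z)$ is a critical point of the function $\Phi + \E[B_u](y)$ on $\Hy$. This function has positive-definite Hessian, and it tends to $\infty$ at infinity by Lemma \ref{lem:escape}. It therefore has exactly one critical point. Smoothness follows from the implicit function theorem.
\end{proof}

We call $Z \colon \R/\ell\mathbb{Z} \to T_o\Hy$ the \textit{center curve} of the pair $(o,k)$. Each $Z(y)$ is a weighted center of mass of the corresponding circle. To describe the weight, put
$$Y = F - Z, \qquad \delta = 1 - |Z|^2, \qquad \theta = \frac{1-k}{2} \in \left[0, \tfrac14\right], \qquad p = \frac{\delta}{(1-\theta)\delta + \theta|Y|^2}.$$

\begin{lem} \label{lem:weights}
We have $0 < p \leq (1-\theta)^{-1}$, and
$$\E[pY] = 0, \qquad \E[p] = 1, \qquad \E\big[p|Y|^2\big] = \delta.$$
In particular, $Z = \E[pF]$. Moreover, $Z$ is continuous in $(o,k,y)$ up to and including $k = 1$.
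\end{lem}

\begin{proof}
The bounds on $p$ are clear. Since $|F| = 1$, we have $|Y|^2 = \delta - 2\langle Z, Y \rangle$, and hence
\begin{equation} \label{eq:p}
\delta/p = \delta - (1-k)\langle Z, Y \rangle = 1 - k|Z|^2 - (1-k)\langle Z, F \rangle.
\end{equation}
By (\ref{eq:SZ}), the right side equals $-\langle \mathsf{S}(Z), o + F \rangle$, up to a positive factor independent of $x$. So, by (\ref{eq:change}), equation (\ref{eq:center}) implies that $\E[p\,(o + F)]$ is a multiple of $o + Z$. This means that $\E[pY] = 0$. Multiplying (\ref{eq:p}) by $p$ and averaging gives $\E[p] = 1$. Then $\E[p|Y|^2] = \E[p\,(\delta - 2\langle Z, Y \rangle)] = \delta$.

Finally, $|Z - U| \leq \E\big[|p - 1|\big] = 2\,\E[(p-1)_+] \leq 2\theta/(1-\theta)$, which gives continuity at $k = 1$.
\end{proof}

\begin{rmk}
Weights of this shape also occur in the Student-type location estimators of robust statistics; see \cite{kent-tyler}.
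\end{rmk}

\subsection{Two Lower Bounds}

We now apply Proposition \ref{prop:moving} to the curve $S = \mathsf{S}(Z)$. By (\ref{eq:center}), the corresponding average is $m = \mathsf{m}(Z)$. Introduce the positive function
$$w = \frac{1 - |Z|^2}{1 - k|Z|^2}.$$
The following identity is verified in the Appendix.

\begin{lem} \label{lem:kinetic}
If $Z$ is a smooth curve in the open unit ball, and $S = \mathsf{S}(Z)$ and $m = \mathsf{m}(Z)$, then
$$\langle m', m' + S' \rangle = \frac{k\,|Z'|^2}{w} + \frac{k^2(1-k^2)\,\langle Z, Z' \rangle^2}{(1 - |Z|^2)(1 - k^2|Z|^2)}.$$
\end{lem}

Together with Proposition \ref{prop:moving}, this gives the first estimate.

\begin{prop} \label{prop:W}
The center curve of $(o,k)$ satisfies
$$W(u) \geq 2\pi k \int \frac{|Z'|^2}{w}\, dy.$$
If $k < 1$ and equality holds, then $|Z|$ is constant and $\nabla_y(f - m) = 0$.
\end{prop}

The second estimate concerns the area in the fixed position $o$.

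\begin{prop} \label{prop:A}
The center curve of $(o,k)$ satisfies
$$A(u_o) \geq 2\pi \int \left(1 - |Z|^2\right) dy.$$
If $k < 1$ and equality holds, then $p \equiv 1$, and $Y(\cdot, y)$ is a first harmonic for every $y$.
\end{prop}

\begin{proof}
We claim that $\E[p^2|Y|^2] \leq \delta$. If $\theta = 0$, then $p = 1$ and this is part of Lemma \ref{lem:weights}. If $\theta > 0$, then the definition of $p$ gives $\theta p^2|Y|^2 = \delta\left(p - (1-\theta)p^2\right)$. Since $\E[p^2] \geq \E[p]^2 = 1$, we obtain
$$\E\big[p^2|Y|^2\big] = \frac{\delta}{\theta}\left(1 - (1-\theta)\,\E[p^2]\right) \leq \delta,$$
with equality only if $p \equiv 1$.

Next, $Y$ and $F - U$ differ by a function of $y$ alone, and $\E[pY] = 0$. Hence
$$\delta = \E\big[\langle pY, Y \rangle\big] = \E\big[\langle pY, F - U \rangle\big] \leq \delta^{1/2}\; \E\big[|F - U|^2\big]^{1/2}.$$
By Wirtinger's inequality in $x$, it follows that $\delta \leq \E[|F - U|^2] \leq \E[|F_x|^2]$. Since $F$ is conformal, $A(u_o) = 2\pi \int \E[|F_x|^2]\, dy$, and the inequality follows.

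If $k < 1$ and equality holds, then $p \equiv 1$, so $Z = U$. Thus $Y = F - U$, and this function gives equality in Wirtinger's inequality.
\end{proof}

\section{Balanced Tori: Proof of Theorem \ref{thm:sym}}

\subsection{The Inequality in Balanced Position}

To the center curve of $(o,k)$ we associate a vector and a number:
$$V(o,k) = \int wZ\, dy \in T_o\Hy, \qquad\qquad G(o,k) = \int w\left(2k|Z|^2 - 1\right) dy.$$
By Lemma \ref{lem:weights}, both are continuous on $\Hy \times [\frac12, 1]$. Since $|Z| < 1$, we always have
\begin{equation} \label{eq:Ghalf}
G\big(o, \tfrac12\big) < 0.
\end{equation}
We call $o$ a \textit{balance point} of $u$ if one of the following holds:
\begin{enumerate}
\item[(i)] $b \leq 1$ and $V(o,1) = 0$.
\item[(ii)] $b > 1$ and $G(o,1) \leq 0$.
\item[(iii)] $b > 1$, and for some $k < 1$ we have both $V(o,k) = 0$ and $G(o,k) = 0$.
\end{enumerate}

\begin{prop} \label{prop:balanced}
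If $o$ is a balance point of $u$, then
$$A(u_o)\, W(u) \geq 4\pi^4.$$
Equality holds if and only if $u_o$ is an embedding onto a product torus.
\end{prop}

\begin{proof}
Product tori give equality by (\ref{eq:product}). We treat the three cases in turn, writing $F = u_o$ and $A = A(u_o)$.

\smallskip
\noindent \textit{Case (i).} This is the argument of Li and Yau \cite{li-yau}. The condition $V(o,1) = 0$ says that $\int_\Sigma F\, dx\, dy = 0$. The Fourier modes of $\Sigma$ are $\exp\left(ijx + i(l - ja)y/b\right)$ with $j, l \in \mathbb{Z}$. If $(j,l) \neq (0,0)$, the corresponding eigenvalue is $|l - j(a + ib)|^2/b^2 \geq 1/b^2$. Therefore
$$W(u) \geq A = \frac12 \int_\Sigma \left(|F_x|^2 + |F_y|^2\right) dx\, dy \geq \frac{4\pi^2 b}{2b^2} \geq 2\pi^2.$$
If $A\, W(u) = 4\pi^4$, then $b = 1$, and $F$ contains only modes with $j^2 + (l - ja)^2 = 1$. Hence
\begin{equation} \label{eq:split}
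F(x,y) = Y(x) + Z(y), \qquad \text{with $Y$ and $Z$ first harmonics of periods $2\pi$ and $\ell$.}
\end{equation}

\smallskip
\noindent \textit{Case (ii).} Take $k = 1$, so that $w = 1$ and $\int |Z|^2\, dy \leq \ell/2$. Proposition \ref{prop:A} gives $W(u) \geq A \geq \pi\ell > 2\pi^2$. The inequality is therefore strict.

\smallskip
\noindent \textit{Case (iii).} Let $L = \int w\, dy$. The condition $G(o,k) = 0$ gives
$$\int k|Z|^2 w\, dy = \frac{L}{2}, \qquad\qquad \int \left(1 - |Z|^2\right) dy = \int \left(1 - k|Z|^2\right) w\, dy = \frac{L}{2}.$$
By Proposition \ref{prop:A}, we have
\begin{equation} \label{eq:AL}
A \geq \pi L.
\end{equation}
Now reparametrize the center curve by $d\tau = w\, dy$. As a function of $\tau$, it has period $L$, and it has mean zero because $V(o,k) = 0$. Proposition \ref{prop:W} and Wirtinger's inequality give
\begin{equation} \label{eq:WL}
W(u) \geq 2\pi k \int_0^L \left|\frac{dZ}{d\tau}\right|^2 d\tau \geq 2\pi \cdot \frac{4\pi^2}{L^2} \int_0^L k|Z|^2\, d\tau = \frac{4\pi^3}{L}.
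\end{equation}
Multiplying (\ref{eq:AL}) and (\ref{eq:WL}) proves the inequality.

Suppose that equality holds. By Proposition \ref{prop:W}, $|Z|$ is constant. So $\tau$ is proportional to $y$, and equality in (\ref{eq:WL}) makes $Z$ a first harmonic in $y$. By Proposition \ref{prop:A}, we have $p \equiv 1$, and each $Y(\cdot, y)$ is a first harmonic. Equations (\ref{eq:SZ}) and (\ref{eq:p}) now show that $\langle S, o + F \rangle$ is constant on $\Sigma$. So, by (\ref{eq:change}), $f - m$ is a non-zero constant multiple of $Y$. The condition $\nabla_y(f - m) = 0$ then says that $\partial_y Y$ is a multiple of $S$. But $\partial_y Y$ is orthogonal to $o$, and $S$ is not. Thus $\partial_y Y = 0$, and (\ref{eq:split}) holds in this case too.

\smallskip
It remains to identify the immersions of the form (\ref{eq:split}). Comparing Fourier coefficients in $|Y(x) + Z(y)|^2 = 1$ shows that $|Y|$ and $|Z|$ are constant and that $\langle Y(x), Z(y) \rangle = 0$ for all $x$ and $y$. Neither $Y$ nor $Z$ vanishes, because $F$ is an immersion. So they are round circles in orthogonal planes. Periodicity under $(2\pi a, 2\pi b)$ forces $a = 0$, and hence $F$ is an embedding onto a product torus.
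\end{proof}

\subsection{Symmetric Tori}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
By Proposition \ref{prop:balanced}, it suffices to show that $o_0$ is a balance point. Each $\psi_g$ preserves the induced metric, and hence its conformal class. It is therefore an isometry of the flat metric.

If $b \leq 1$, then $2\pi V(o_0, 1) = \int_\Sigma u\, dx\, dy$ is fixed by $\Gamma$. It must vanish, so (i) holds.

If $b > 1$, then $\pm(2\pi, 0)$ are the only shortest non-zero lattice vectors. So each $\psi_g$ has the form $(x,y) \mapsto (\pm x + x_0, \pm y + y_0)$, with independent signs. By the uniqueness in Proposition \ref{prop:center}, the center curve of $(o_0, k)$ satisfies $Z(\pm y + y_0) = gZ(y)$. Thus $V(o_0, k)$ is fixed by $\Gamma$, and so it vanishes for every $k$. If $G(o_0, 1) \leq 0$, then (ii) holds. Otherwise, (\ref{eq:Ghalf}) and the intermediate value theorem give (iii).
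\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lens}]
Let $\Gamma \subset \pi_1(M) \subset \mathrm{O}(n+1)$ be the image of the fundamental group of the torus. It is non-trivial and acts freely on $\Sp^n$, so it fixes no non-zero vector. The corresponding $N$-fold cover of the torus lifts to a symmetric torus in $\Sp^n$. Theorem \ref{thm:sym} gives
$$N^2 \alpha \left(\alpha + \int |H|^2\, dA\right) \geq 4\pi^4,$$
together with the equality case. For $\mathbb{RP}^n$ and for $3$-dimensional lens spaces, every $\T_r$ is invariant under the deck group, in suitable coordinates. By (\ref{eq:product}), the quotients realize all areas in $(0, 2\pi^2/N]$.
\end{proof}

\section{The Conformal Area: Proof of Theorem \ref{thm:main}}

\subsection{Reduction to the Existence of a Balance Point}

Without symmetry, we have to move the base point $o$.

\begin{prop} \label{prop:exists}
Every immersed torus in $\Sp^n$ has a balance point.
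\end{prop}

We postpone the proof to $\S$\ref{sec:exists}, and first draw the consequences.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $o$ be a balance point. By Proposition \ref{prop:balanced},
$$A_c(u)\, W(u) \geq A(u_o)\, W(u) \geq 4\pi^4.$$
If equality holds throughout, then $u_o$ is an embedding onto a product torus $\T_r$ whose area equals its conformal area. Lemma \ref{lem:bryant} then gives $\frac13 \leq r^2 \leq \frac23$. Conversely, these tori give equality by Lemma \ref{lem:bryant} and (\ref{eq:product}), and both $A_c$ and $W$ are M\"obius invariant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:half}]
If $o$ is a balance point, then the integral in question for $u_o$ equals
$$\tfrac12\big(A(u_o) + W(u)\big) \geq \sqrt{A(u_o)\, W(u)} \geq 2\pi^2.$$
Now let $0 \leq \epsilon < \frac12$, and consider $\T_r$ with $\frac13 \leq r^2 \leq \frac23$. The largest value of $\int (1 + \epsilon|H|^2)\, dA$ among its M\"obius images is
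$$(1 - \epsilon)A_c(\T_r) + \epsilon W(\T_r) = 2\pi^2\left((1-\epsilon)\sigma + \frac{\epsilon}{\sigma}\right).$$
This is less than $2\pi^2$ whenever $\frac{\epsilon}{1-\epsilon} < \sigma < 1$, which holds for $r^2 \neq \frac12$ close to $\frac12$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exists}} \label{sec:exists}

By Lemma \ref{lem:escape}, there is a closed geodesic ball $\mathcal{B} \subset \Hy$ centered at $o_0$ such that $\E[1 + \langle u_o, \mathbf{n} \rangle] \leq \frac12$ for all $o \in \partial\mathcal{B}$ and all $y$. Here $\mathbf{n}$ is the outward unit normal. Let $o \in \partial\mathcal{B}$ and $k \in [\frac12, 1]$. Since $1 + \langle u_o, \mathbf{n} \rangle \geq 0$ and $p \leq \frac43$, Lemma \ref{lem:weights} gives
$$1 + \langle Z, \mathbf{n} \rangle = \E\big[p\,(1 + \langle u_o, \mathbf{n} \rangle)\big] \leq \tfrac23.$$
Therefore
\begin{equation} \label{eq:inward}
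\langle V(o,k), \mathbf{n} \rangle < 0 \qquad \text{for all } o \in \partial\mathcal{B} \text{ and } k \in \left[\tfrac12, 1\right].
\end{equation}

Let $P \colon \Hy \to \mathcal{B}$ and $Q \colon \R \to [\frac12, 1]$ be the nearest-point projections. If $P(\exp_o V(o,k)) = o$, then either $V(o,k) = 0$, or else $o \in \partial\mathcal{B}$ and $V(o,k)$ is a positive multiple of $\mathbf{n}$. The second possibility is excluded by (\ref{eq:inward}).

If $b \leq 1$, apply Brouwer's theorem to the self-map $o \mapsto P(\exp_o V(o,1))$ of $\mathcal{B}$. A fixed point satisfies (i). This is Hersch's lemma.

If $b > 1$, apply Brouwer's theorem to the self-map of $\mathcal{B} \times [\frac12, 1]$ given by
$$(o,k) \mapsto \Big(P\big(\exp_o V(o,k)\big),\; Q\big(k - G(o,k)\big)\Big).$$
At a fixed point we have $V(o,k) = 0$, and $k \neq \frac12$ by (\ref{eq:Ghalf}). If $\frac12 < k < 1$, then $G(o,k) = 0$, which is (iii). If $k = 1$, then $G(o,1) \leq 0$, which is (ii). \qed

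\section{Appendix: Proof of Lemma \ref{lem:kinetic}}

Both sides of the identity are continuous functions of $(Z, Z')$, so we may assume that $Z = t\xi$ with $t > 0$ and $|\xi| = 1$. The vector $\xi'$ is orthogonal to both $o$ and $\xi$. Differentiating (\ref{eq:polar}) and projecting to $T_S\Hy$ gives
$$S' = s'\, \mathbf{r} + \sinh s\; \xi', \qquad\qquad m' = kt'\, \mathbf{r} + kt \cosh s\; \xi'.$$
Therefore
\begin{equation} \label{eq:app}
\langle m', m' + S' \rangle = kt'\,(kt' + s') + kt \cosh^2 s\,(kt + \tanh s)\,|\xi'|^2.
\end{equation}

From (\ref{eq:SZ}), we have
$$\cosh^2 s = \frac{(1 - kt^2)^2}{(1 - t^2)(1 - k^2t^2)}, \qquad\qquad kt + \tanh s = kt + \frac{(1-k)t}{1 - kt^2} = \frac{t\,(1 - k^2t^2)}{1 - kt^2}.$$
So the second term of (\ref{eq:app}) equals $kt^2|\xi'|^2/w$.

For the first term, we use $ds/dt = (1-t^2)^{-1} - k(1 - k^2t^2)^{-1}$. The coefficient of $(t')^2$ is then
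$$k^2 + \frac{k}{1 - t^2} - \frac{k^2}{1 - k^2t^2} = \frac{k\,(1 - kt^2)}{1 - t^2} + k^2\left(\frac{1}{1 - t^2} - \frac{1}{1 - k^2t^2}\right) = \frac{k}{w} + \frac{k^2(1 - k^2)\,t^2}{(1 - t^2)(1 - k^2t^2)}.$$
Since $|Z'|^2 = (t')^2 + t^2|\xi'|^2$ and $\langle Z, Z' \rangle = tt'$, the lemma follows. \qed

\end{document}
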